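# Ordinary modules for admissible W-algebras of simple Lie algebras and of $\mathfrak{osp}_{1|2n}$: all nilpotent orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Creutzig, Genra and Linshaw proved that the ordinary modules of $L_k(\mathfrak{osp}_{1|2n})$ at admissible level form a fusion supercategory. This is the case $f=0$ of a theorem about the simple W-algebras $\mathcal W_k(\mathfrak g,f)$. Let $\mathfrak g$ be a simple Lie algebra or $\mathfrak{osp}_{1|2n}$, let $k$ be admissible, and let $f$ be any element of the associated variety of $L_k(\mathfrak g)$. We prove that the ordinary $\mathcal W_k(\mathfrak g,f)$-modules form a finite semisimple category, and that the $C_1$-cofinite ones form a braided fusion category. We also show that Zhu's functor is an equivalence on all positive-energy modules. As a consequence, all exceptional W-superalgebras of $\mathfrak{osp}_{1|2n}$ are lisse and rational, as Creutzig and Linshaw conjectured in the principal case.

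## 1. Introduction

Let $\mathfrak g$ be a simple Lie algebra or $\mathfrak{osp}_{1|2n}$, and let $G$ be the simply connected group of $\mathfrak g_{\bar0}$. Let $k$ be an admissible level. For $\mathfrak{osp}_{1|2n}$ this means that $k=a/b$ in lowest terms, with
$$b\,(k+n+\tfrac12)\ge n+\tfrac12\quad(b\text{ odd}),\qquad b\,(k+n+\tfrac12)\ge 2n-1\quad(b\text{ even}).\tag{1}$$
See [GS, CGL]. In all cases $k$ is admissible for $\mathfrak g_{\bar0}$. The associated variety of $L_k(\mathfrak g_{\bar0})$ is therefore the closure of a nilpotent orbit $\mathbb O_k$ [A2].

### Previously known results

**The zero orbit.** Ordinary $L_k(\mathfrak g)$-modules form a finite semisimple category [A4, GS]. For Lie algebras it is a braided tensor category [CHY], and it is rigid in types ADE [C]. The main theorem of [CGL] gives a fusion supercategory for $\mathfrak{osp}_{1|2n}$. It also gives semisimplicity of the Ramond sector, and rigidity for $\mathfrak{sp}_{2n}$ at the same levels.

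Rigidity for all simple Lie algebras now follows from Etingof–Penneys [EP]. Liu and Wang [LW] identify the category with a quantum group category in types ADE, and in the other types subject to an announced companion paper. A partial strong identity property, attached to the finite-dimensional factors of the Zhu algebra of $L_k(\mathfrak g)$, is studied in [V].

**The open orbit.** For a Lie algebra $\mathfrak g$ and $f\in\mathbb O_k$, the algebra $\mathcal W_k(\mathfrak g,f)$ is lisse [A2] and rational. Rationality is due to Arakawa [A3] for principal $f$, to Arakawa–van Ekeren [AE] in many further cases, and to McRae [M] in general. For $\mathfrak{osp}_{1|2n}$ and principal $f$, rationality is the subject of [CL, Conjecture 7.1].

**Intermediate orbits.** For Lie algebras, $\mathcal W_k(\mathfrak g,f)$ is quasi-lisse, and so has finitely many simple ordinary modules [AK]. Semisimplicity results for "stable" modules, an analogue of category $\mathcal O$, are obtained in [AEL, §7] when $f$ is of standard Levi type.

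### The new result

Fix $f\in\overline{\mathbb O}_k$ and an $\mathfrak{sl}_2$-triple $(e,2x,f)$. Let $\mathcal W_k(\mathfrak g,f)$ be the simple W-algebra for the grading by $\operatorname{ad}x$. Let $\gamma\in G$ be any element of finite order that centralizes the triple. For $\mathfrak{osp}_{1|2n}$, the choice $\gamma=-1$ gives the Ramond sector.

**Theorem.** *Put $\mathcal W=\mathcal W_k(\mathfrak g,f)$.*

**(A)** *The functor of singular vectors is an equivalence from all positive-energy $\gamma$-twisted $\mathcal W$-modules to all modules over the Zhu algebra $\mathrm{Zhu}_\gamma(\mathcal W)$. No finiteness or weight condition is imposed.*

**(B)** *The category of ordinary $\gamma$-twisted $\mathcal W$-modules is semisimple and has finitely many simple objects.*

**(C)** *The $C_1$-cofinite ordinary untwisted $\mathcal W$-modules form a rigid braided tensor category under the Huang–Lepowsky–Zhang tensor product. They therefore form a braided fusion (super)category.*

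**(D)** *The associated variety of $\mathcal W$ is $\overline{\mathbb O}_k\cap(f+\mathfrak g_{\bar0}^e)$. If $f\in\mathbb O_k$, then $\mathcal W$ is lisse and $\gamma$-rational.*

For $f=0$ every ordinary module is $C_1$-cofinite. So (B) and (C) contain the semisimplicity, finiteness and rigidity statements of [CGL].

To my knowledge the following are new: (A)–(C) for arbitrary intermediate orbits, already for Lie algebras, and the whole theorem for general $f\ne0$ in $\mathfrak{osp}_{1|2n}$. For Lie algebras and $\gamma=1$, part (D) is known. I do not compute fusion rules or identify the categories with quantum group categories.

**Corollary.** *Let $k+n+\frac12=\frac p{2q}$ with $p,q$ coprime. Assume $p,q\ge2n-1$ if $p+q$ is odd, and $p,q\ge 2n+1$ if $p+q$ is even. Then the simple principal W-superalgebra $\mathcal W_k(\mathfrak{osp}_{1|2n})$ is lisse and rational.*

This covers the levels $k+n+\frac12=\frac{p}{2(p+q')}$ of the Creutzig–Linshaw conjecture, which come from admissible levels $-(2n-1)+p/q'$ of $\mathfrak{so}_{2n+1}$.

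*Remark on levels.* The hypothesis of [CGL, Theorem 4.2] is equivalent to (1) when "non-degenerate" has the meaning of [A3], whose rationality theorem is used there. The coprincipal bound printed in [CGL] has $h^\vee$ where [A3] has ${}^Lh^\vee$. The additional levels this would allow are not considered here.

**Method.** Finite-dimensional modules of a finite W-algebra are most naturally related to Whittaker modules. We therefore first extend complete reducibility from category $\mathcal O$ to a statement about arbitrary top spaces, using Harish-Chandra bimodules. We then transport it to $\mathcal W$ by a reduction functor on Whittaker modules.

The use of Verma and dual Verma modules follows Arakawa [A1]. The filtration argument adapts Gan–Ginzburg [GG]. The functor is an elementary relative of Raskin's affine Skryabin theorem [R]. The use of Losev's theorem follows [AE].

## 2. Conventions and quoted results

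Modules are superspaces and morphisms are even. The supersymmetric algebra is written $S(\cdot)$. Odd letters are not repeated in ordered monomials. Signs that play no role are written $\pm$.

For $v$ of conformal weight $\operatorname{wt}v$, write $Y(v,z)=\sum v_{(n)}z^{-n-1}=\sum v_mz^{-m-\operatorname{wt}v}$. Put $\ell=2\operatorname{ord}\gamma$.

A *graded module* is a weak $\gamma$-twisted module $M=\bigoplus_{d\in\frac1\ell\mathbb Z_{\ge0}}M_d$ with $v_mM_d\subset M_{d-m}$. A module has *positive energy* if it admits such a grading. It is *ordinary* if it is the sum of finite-dimensional generalized $L_0$-eigenspaces, with eigenvalues bounded below in each coset of $\mathbb Z$.

Let $\Omega(M)$ be the space of *singular vectors*, those killed by all $v_m$ with $m>0$. Call a graded module *top-generated* if $M_0$ generates it, and *top-cogenerated* if $\Omega(M)=M_0$. The latter holds exactly when every nonzero graded submodule meets $M_0$.

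We use standard Zhu theory [DSK]. The Zhu algebra acts on $\Omega(M)$. The functor $\Omega$ has a left adjoint $\mathbb V$, and $\mathbb V(E)$ is top-generated with top $E$. If the vertex algebra is strongly generated by elements $w^i$ of positive weight, then:

- singularity can be tested on the modes of the $w^i$;
- ordered monomials in the $w^i_0$ span the Zhu algebra;
- ordered monomials in the negative modes $w^i_m$, applied to $M_0$, span any top-generated $M$.

We also use the following results.

**(Q1)** [A4, GS] Every highest weight $L_k(\mathfrak g)$-module is simple. If $\mathfrak g$ is a Lie algebra, there are finitely many of them, and their highest weights are admissible, hence regular dominant.

**(Q2)** [GK] If $\mathfrak g$ is a Lie algebra, these modules have no self-extensions at level $k$, even if the Cartan subalgebra is allowed to act non-semisimply.

**(Q3)** [CGL, Theorem 4.2] The even currents of $L_k(\mathfrak{osp}_{1|2n})$ generate $L_k(\mathfrak{sp}_{2n})$, which is a graded $\widehat{\mathfrak{sp}}_{2n}$-module direct summand.

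For a reductive Lie algebra $\mathfrak r$, put $U=U(\mathfrak r)$. A *Harish-Chandra (HC) bimodule* is a finitely generated $U$-bimodule whose adjoint action is a direct sum of finite-dimensional simple modules.

**(Q4)** [BG, J] Let $\lambda$ be regular dominant, not necessarily integral, and let $\mathfrak m$ be the kernel of its central character. Then $B\mapsto B\otimes_UM(\lambda)$ is an equivalence from HC bimodules with $B\mathfrak m=0$ to the part of $\mathcal O$ whose weights differ from $\lambda$ by integral weights. The ideal $J_\lambda=\operatorname{Ann}L(\lambda)$ is maximal, and $U/J_\lambda$ corresponds to $L(\lambda)$. The ad-finite endomorphisms of $M(\lambda)$ are exactly $U/\mathfrak mU$. With $W_\lambda$ the integral Weyl group,
$$\operatorname{ch}L(\lambda)=\sum_{w\in W_\lambda}\operatorname{sgn}(w)\operatorname{ch}M(w\cdot\lambda).$$

**(Q5)** [Lo1, Theorem 1.2.2; Lo2, Theorem 1.2.2] Let $\mathfrak r$ be semisimple, and let $Z$ be the centralizer of an $\mathfrak{sl}_2$-triple in a connected group with Lie algebra $\mathfrak r$. For a finite-dimensional module $E$ over the finite W-algebra, the annihilator in $U$ of its Skryabin module depends only on $\operatorname{Ann}E$. Call it $(\operatorname{Ann}E)^\dagger$. The group $Z$ acts on ideals through its component group. The map $\dagger$ preserves finite intersections, is constant on $Z$-orbits, and is injective on $Z$-stable ideals of finite codimension.

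**(Q6)** [CMOY, Theorem 2.25] If the $C_1$-cofinite ordinary modules of a $\frac12\mathbb Z$-graded vertex operator superalgebra are closed under contragredients, they carry the Huang–Lepowsky–Zhang braided tensor structure.

**(Q7)** [EP] A semisimple braided r-category of moderate growth is rigid. An r-category is a monoidal category with an anti-equivalence $N\mapsto N'$ and natural isomorphisms $\operatorname{Hom}(M\boxtimes N,\mathbf 1)\cong\operatorname{Hom}(M,N')$. Moderate growth is automatic when there are finitely many simple objects.

## 3. The affine algebra

Let $\mathfrak g_j$ be the $j$-eigenspace of $\operatorname{ad}x$. Give the current $a\in\mathfrak g_j$ the weight $1-j$. Let $K$ be the maximal ideal of $V^k(\mathfrak g)$.

Let $\hat{\mathfrak g}$ be the Lie superalgebra of $\gamma$-twisted modes $a_m$, and let $\hat{\mathfrak g}_\pm$ be its parts with $\pm m>0$. The currents that have a zero mode form the fixed subalgebra $\mathfrak l$ of $\gamma e^{2\pi i\operatorname{ad}x}$. It contains the triple, and it acts on modules by $a\mapsto a_0-k(x|a)$.

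Put $\mathfrak r=\mathfrak l_{\bar0}$, which is reductive. Either $\mathfrak l=\mathfrak r$, or $\mathfrak l$ is the direct sum of some $\mathfrak{osp}_{1|2r}$ and a reductive Lie algebra.

Choose a Cartan subalgebra $\mathfrak h\ni x$ with $\gamma\in\exp(2\pi i\mathfrak h_{\mathbb Q})$. Spectral flow [Li] identifies twisted with untwisted modules, and preserves the property of being an $L_k$-module. The affine root $\alpha+n\delta$ then has mode index $n+\alpha(\xi)$ for some $\xi\in\mathfrak h_{\mathbb Q}$.

Using the affine Weyl group, move $\xi$ into the closed fundamental alcove. Then $\mathfrak l$ is the Levi factor of a standard parabolic with nilradical $\hat{\mathfrak g}_+$. Thus (Q1) and (Q2) apply to modules generated by highest weight $\mathfrak l$-modules placed in degree $0$.

Let $A$ and $A^{ev}$ be the twisted Zhu algebras of $L_k(\mathfrak g)$ and $L_k(\mathfrak g_{\bar0})$ for this grading. They are quotients of $U(\mathfrak l)$ and $U=U(\mathfrak r)$. By (Q3), the map $U\to A$ factors through $A^{ev}$.

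**Lemma 3.1.** *Let $\lambda$ be regular dominant, and let $B\neq0$ be an HC bimodule with $BJ_\lambda=0$. Then $B$ is semisimple and $B\otimes_UL(\lambda)\ne0$. If also $J_\lambda B=0$ and the adjoint weights of $B$ lie in the root lattice, then $B$ is a sum of copies of $U/J_\lambda$.*

*Proof.* Under (Q4), $B$ corresponds to $B\otimes_UL(\lambda)$. This is a quotient of $V\otimes L(\lambda)$ for a finite-dimensional semisimple module $V$. We have
$$\operatorname{ch}(V\otimes L(\lambda))=\sum_\nu\dim V_\nu\sum_{w\in W_\lambda}\operatorname{sgn}(w)\operatorname{ch}M(w\cdot(\lambda+\nu)).$$
Each inner sum is $0$ or $\pm\operatorname{ch}L(\mu)$ with $\mu$ regular dominant. So all composition factors have dominant highest weights. There are no extensions between such modules in $\mathcal O$, which gives semisimplicity.

For the last claim, $\lambda$ is the only dominant weight in its dot-orbit that is congruent to $\lambda$ modulo the root lattice. ∎

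For $\mathfrak r=\mathfrak g$ the next lemma is in [AE]. The thickened Verma module in the proof is due to Soergel [S].

**Lemma 3.2.** *$A^{ev}$ is a finite product of algebras $U/J_\lambda$ with $\lambda$ regular dominant.*

*Proof.* By Duflo's theorem and (Q1), $A^{ev}$ has finitely many primitive ideals, all of the form $J_\lambda$ with $\lambda$ regular dominant. Its Jacobson radical is nilpotent. So it is a finite product of algebras $A_\lambda$, each killed by a power $\mathfrak m^N$ of the kernel of one central character.

Let $\mathfrak m_\mu\subset S(\mathfrak h)$ be the maximal ideal of the weight $\mu$. Consider the finitely generated modules that are locally finite over the Borel subalgebra $\mathfrak b$, and in which $\mathfrak m_\mu^N$ kills the generalized $\mu$-weight space for each $\mu$. Since $\lambda$ is dominant,
$$T=U\otimes_{U(\mathfrak b)}S(\mathfrak h)/\mathfrak m_\lambda^N$$
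is projective in this category. Hence the functor $\mathcal L(Y)=\bigoplus_VV\otimes\operatorname{Hom}_{\mathfrak r}(V\otimes T,Y)\subset\operatorname{Hom}_{\mathbb C}(T,Y)$ is exact. Here $V$ runs over the finite-dimensional simple modules.

The natural map $B\to\mathcal L(B\otimes_UT)$ is bijective for $B=U/\mathfrak mU$, by (Q4). Since $\lambda$ is regular, the centre of $U$ modulo $\mathfrak m^N$ is $S(\mathfrak h)/\mathfrak m_\lambda^N$. Both $U/\mathfrak m^NU$ and $T$ are free over this ring. Filtering by powers of $\mathfrak m$ gives bijectivity for $U/\mathfrak m^NU$.

Bijectivity follows for $V\otimes U/\mathfrak m^NU$, and then for $A_\lambda$ by right exactness. Thus $A_\lambda$ acts faithfully on $A_\lambda\otimes_UT$.

This module has finite length, and by (Q1) all its composition factors are $L(\lambda)$. Let $Y$ be an $A^{ev}$-module that is a self-extension of $L(\lambda)$. By (Q1), $\mathbb V(Y)$ is a self-extension of a simple highest weight module. It splits by (Q2), so $\mathfrak h$ acts semisimply on $Y$, and $Y$ splits. Hence $A_\lambda\otimes_UT$ is semisimple, and $A_\lambda=U/J_\lambda$. ∎

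**Lemma 3.3.** *For $\mathfrak l$-modules $Y$ there is a functorial projection $Y^{\mathfrak r}\to Y^{\mathfrak l}$. Consequently:*

1. *A surjection of $\mathfrak l$-modules or bimodules that splits over $\mathfrak r$ splits over $\mathfrak l$.*
2. *$A$ is a finite product of simple superalgebras, whose identity elements lift to the centre $\mathcal Z$ of $U(\mathfrak l)$.*

*Proof.* We have $Y^{\mathfrak r}=\operatorname{Hom}_{\mathfrak l}(\operatorname{Ind}_{\mathfrak r}^{\mathfrak l}\mathbb C,Y)$. The surjection $\operatorname{Ind}_{\mathfrak r}^{\mathfrak l}\mathbb C\to\mathbb C$ splits, because finite-dimensional $\mathfrak{osp}_{1|2r}$-modules are semisimple. This gives the projection. Applying it to Hom spaces gives (1).

By Lemmas 3.1 and 3.2, $A$ is a semisimple $U$-bimodule of finite length. By (1), each of its ideals has a complementary ideal. To lift a central idempotent, lift it to an $\mathfrak r$-invariant element and apply the projection. ∎

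**Proposition 3.4.** *Every top-generated graded $L_k(\mathfrak g)$-module is top-cogenerated.*

*Proof.* Let $\mathbb M=\mathbb V(A)$, with its right $A$-action. Each $\mathbb M_d$ is an HC bimodule whose right action factors through $A^{ev}$. For $d>0$, the positive modes define a bimodule map
$$s_d:\mathbb M_d\longrightarrow\bigoplus_{0<m\le d}\operatorname{Hom}(\hat{\mathfrak g}_{[m]},\mathbb M_{d-m}),$$
where $\hat{\mathfrak g}_{[m]}$ is the space of modes of index $m$. The source and target are semisimple by Lemmas 3.1 and 3.2. In particular $B=\ker s_d$ is a direct summand.

Take $\lambda$ occurring in Lemma 3.2. The $L_k(\mathfrak g)$-module $\mathbb M\otimes_UL(\lambda)$ has a finite filtration by highest weight modules generated in degree $0$. These are simple by (Q1), so the module is top-cogenerated. Its subspace $B\otimes_UL(\lambda)$ consists of singular vectors of degree $d$, and therefore vanishes. Lemma 3.1 gives $B=0$.

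So $s_d$ is a *split* injection, and it stays injective after tensoring with any module. Hence $\mathbb M\otimes_UN$ is top-cogenerated for every $A$-module $N$.

By Lemma 3.3, $N$ is a summand of $A\otimes_UN$. So $\mathbb V(N)=\mathbb M\otimes_AN$ is a summand of $\mathbb M\otimes_UN$, and is top-cogenerated. It is therefore the only top-generated module with top $N$. ∎

## 4. The reduction functor

### 4.1. The BRST complex

We recall the construction of [KW]. Put $\chi=(f|\cdot)$ and $C=V^k(\mathfrak g)\otimes F$. The free field algebra $F$ has the following generators, where $j>0$:

| generator | label | weight | ghost number |
|---|---|---|---|
| $\varphi_a$ | $a\in\mathfrak g_j$ | $1-j$ | $-1$ |
| $\varphi^b$ | $b\in\mathfrak g_j^*$ | $j$ | $1$ |
| $\Phi_a$ | $a\in\mathfrak g_{1/2}$ | $1/2$ | $0$ |

Here $[\Phi_a{}_\lambda\Phi_{a'}]=\chi([a,a'])$. For $a\in\mathfrak g_{>0}$ put $\hat a=a+\chi(a)+\Phi_a$, where $\Phi_a=0$ on $\mathfrak g_{\ge1}$. The differential $D$ is the zero mode of $\sum\pm\hat e_\alpha\varphi^\alpha$ plus the usual cubic ghost term. It preserves weights.

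Let $R$ be the span of the generators of $F$ and the shifted currents $a+\chi(a)$. For $u\in R$, let $D_1u$ be the part of $Du$ that is linear in $R$ and has no derivatives. The remaining terms of $Du$ are quadratic or are derivatives.

The complex $(R,D_1)$ is the direct sum of the acyclic complex $\varphi_a\mapsto\pm\hat a$ and the complex
$$R^-:\quad \mathfrak g_{\le0}\oplus\Phi(\mathfrak g_{1/2})\longrightarrow\mathfrak g_{>0}^*,\qquad a,\ \Phi_a\longmapsto\pm\chi([a,\cdot]).$$
The latter map is onto, with kernel $\mathfrak g^f$.

We use the following from [KW, §§2, 4]. For $a\in\mathfrak g_{\le0}$ there are currents $J^a=a+(\text{ghost bilinear})$. Together with $\Phi_a$, $\varphi^b$ and $1$, they close linearly under the $\lambda$-bracket and freely generate a $D$-stable subalgebra $C^-$. Its generators have positive weight.

The cohomology $\mathcal W^k=H(C,D)$ is freely generated by cocycles $w^i\in C^-$ of ghost number $0$, whose linear parts $a^i$ form a basis of $\mathfrak g^f$. We take all generators to be homogeneous $\gamma$-eigenvectors.

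Define the **order** of a generator by
$$|u|=\operatorname{wt}u-\tfrac14 .$$
Give all modes and derivatives of $u$ the same order, and add orders in monomials. Then
$$Du=D_1u+(\text{lower order}),\qquad w^i=a^i+(\text{lower order}).\tag{2}$$

Let $\mathfrak a=\mathfrak a_<\oplus\mathfrak a_0\oplus\mathfrak a_>$ be the Lie superalgebra of twisted modes of $R$, split by the sign of the index. Its central element is identified with $1$.

Commutators strictly lower order. Indeed, the linear term of $[u_m,v_n]$ has order $|u|+|v|-\frac34$. A scalar term occurs only if $\operatorname{wt}u+\operatorname{wt}v\in\{1,2\}$, and then $|u|+|v|>0$. Hence
$$\operatorname{gr}U(\mathfrak a)=S(R_<\oplus R_0\oplus R_>),$$
where $R_<,R_0,R_>$ are the complexes of modes of $R$. Their cohomologies are the corresponding spaces of modes of $\mathfrak g^f$. We write these as $\mathfrak g^f_<$, $\mathfrak l^f$ and $\mathfrak g^f_>$.

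Call a filtration of a twisted $C$-module *compatible* if each $u_m$ raises it by at most $|u|$. The modes of any monomial then raise it by at most the order of that monomial. This is because, on a given vector, a mode of $u_{(n)}v$ acts as a finite combination of products of a mode of $u$ and a mode of $v$.

### 4.2. Degree zero

The zero modes of the currents and of the $\Phi_a$ generate $\mathcal U=U(\mathfrak l)\otimes\mathbb A$, where $\mathbb A$ is the Weyl–Clifford algebra of $\mathfrak l_{1/2}$. Embed $\mathfrak n=\mathfrak l_{>0}$ in $\mathcal U$ by $a\mapsto\hat a_0$.

A $\mathcal U$-module $N$ is *Whittaker* if $\mathfrak n$ acts locally nilpotently. Let $P(N)=N\otimes S(\varphi^b_0)$ be its Chevalley–Eilenberg complex. Put
$$Q=\mathcal U/\mathcal U\mathfrak n,\qquad\mathsf W=Q^{\mathfrak n}=\operatorname{End}_{\mathcal U}(Q)^{op}.$$
When $\mathfrak l$ is a Lie algebra, $\mathsf W$ is the finite W-algebra as presented in [GG] with zero isotropic subspace. The usual Skryabin module of $E$ is then a $U(\mathfrak l)$-quotient of $Q\otimes_{\mathsf W}E$.

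Let $\mathcal B$ be the category of graded $V^k(\mathfrak g)$-modules $X$ with a supercommuting, degree-preserving action of $\mathbb A$, such that every $X_d$ is Whittaker.

For $X\in\mathcal B$ put $C(X)=X\otimes\mathcal F$. Here $\mathcal F$ is the Fock space freely generated by the $\varphi^b_0$ and the negative modes of the generators of $F$. Then $C(X)$ is a graded $C$-module, so its cohomology groups $H^i(X)$ are graded $\mathcal W^k$-modules.

The factors in each term of the BRST current supercommute, so only their zero modes contribute in degree $0$. Thus $C(X)_0=P(X_0)$ as a complex.

The next lemma is the form of the theorems of Skryabin and De Sole–Kac that we need.

**Lemma 4.1.** *We have $\mathrm{Zhu}_\gamma(\mathcal W^k)=\mathsf W$. The functors $E\mapsto Q\otimes_{\mathsf W}E$ and $N\mapsto N^{\mathfrak n}$ are inverse equivalences between $\mathsf W$-modules and Whittaker modules.*

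*For $N=Q\otimes_{\mathsf W}E$, the complex $P(N)$ has an exhaustive filtration, bounded below and compatible with $\mathfrak a_0$, such that $\operatorname{gr}P(N)=S(R')\otimes E$. Here $R'$ is an acyclic quotient of $R_0$.*

*Proof.* Let $R_0^+$ be the span of the $\varphi_{a,0}$ and $\hat a_0$. By PBW, $\operatorname{gr}P(Q)=S(R_0/R_0^+)$. Its generators have positive order, and its cohomology is $S(\mathfrak l^f)$, in ghost number $0$.

By (2), the ordered monomials in the $w^i_0$, applied to $1\in Q$, therefore form a basis of $\mathsf W$. The action of the Zhu algebra on $\mathsf W=H^0(P(Q))$ commutes with right multiplication. It thus defines a homomorphism to $\mathsf W$ that sends a spanning set to a basis. This proves the first claim.

Put $R'=R_0/(R_0^+\oplus\mathfrak l^f)$, which is acyclic. The same computation shows that $P(Q)$ is filtered-free over $\mathsf W$, on ordered monomials lifting a basis of $S(R')$. Place $E$ in order $0$ and give $P(N)=P(Q)\otimes_{\mathsf W}E$ the induced filtration. Its associated graded is $S(R')\otimes E$. Consequently $H^0(\mathfrak n,N)=E$ and $H^{>0}(\mathfrak n,N)=0$.

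For any Whittaker $N$, it follows that the kernel of $Q\otimes_{\mathsf W}N^{\mathfrak n}\to N$ has no invariants, and so is zero. By the vanishing of $H^1$, the same holds for the cokernel. ∎

### 4.3. All degrees

For Whittaker $N$, the induced and coinduced modules
$$\Delta(N)=U(\hat{\mathfrak g}_-)\otimes N,\qquad\nabla(N)=\bigoplus_d\operatorname{Hom}(U(\hat{\mathfrak g}_+)_d,N)$$
lie in $\mathcal B$.

**Lemma 4.2.** *Let $E=N^{\mathfrak n}$. Both modules have $H^i=0$ for $i\ne0$. The module $H^0(\Delta N)$ is the universal $\mathcal W^k$-module generated by the top $E$. The module $H^0(\nabla N)$ is top-cogenerated.*

*Proof.* We have $C(\Delta N)=U(\mathfrak a_<)\otimes P(N)$. The tensor product filtration is compatible, by PBW. By (2) and $[D,u_m]=(Du)_m$, it is $D$-stable, with associated graded complex $S(R_<)\otimes S(R')\otimes E$. This has cohomology $S(\mathfrak g^f_<)\otimes E$, in ghost number $0$.

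In each degree the filtration is discrete, exhaustive and bounded below. Hence the spectral sequence converges, and $\operatorname{gr}H(\Delta N)=S(\mathfrak g^f_<)\otimes E$. By (2), the ordered monomials in the negative modes $w^i_m$, applied to a basis of $E$, form a basis of $H^0(\Delta N)$. The same monomials span the universal module, so the two modules coincide.

For $\nabla N$, let $\mathrm{pr}$ be the projection of $C(\nabla N)$ to degree $0$. The map $y\mapsto(b\mapsto\mathrm{pr}(by))$ identifies $C(\nabla N)$, degree by degree, with $\operatorname{Hom}(U(\mathfrak a_>),P(N))$. Define
$$\mathsf F_p=\{y:\ \mathrm{pr}(by)\in\mathsf F_{p+|b|}P(N)\text{ for every monomial }b\text{ in }\mathfrak a\}.$$
This filtration is compatible by definition. By PBW it suffices to test ordered monomials in $\mathfrak a_>$, and there are finitely many of each degree. So the filtration is exhaustive and bounded below in each degree.

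We have $\mathrm{pr}(bDy)=\pm D\,\mathrm{pr}(by)\mp\mathrm{pr}([D,b]y)$. By (2), the filtration is $D$-stable, with associated graded complex $\operatorname{Hom}(S(R_>),S(R')\otimes E)$. Therefore
$$\operatorname{gr}H(\nabla N)=\operatorname{Hom}(S(\mathfrak g^f_>),E),$$
in ghost number $0$. For $m>0$, the mode $w^i_m$ acts here by precomposition with multiplication by $a^i_m$. No nonzero element of positive degree is killed by all these operators. ∎

Write $H=H^0$.

**Proposition 4.3.** *Let $X\in\mathcal B$.*

1. *$H^i(X)=0$ for $i\neq0$. In particular $H$ is exact.*
2. *The map $\Omega(X)^{\mathfrak n}\to\Omega(HX)$, $v\mapsto[v\otimes1]$, is bijective.*
3. *Every graded submodule of $HX$ equals $HY$ for a subobject $Y\subset X$.*

*Proof.* (1) Restrict $X$ to the non-negative modes and induce back. This gives a surjection $\tilde\Delta(X)\to X$. Restricting to the non-positive modes and coinducing gives an injection $X\to\tilde\nabla(X)$. Both maps are bijective in the lowest degree of $X$.

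The two modules have filtrations, finite in each degree, by shifts of the $\Delta(X_d)$ and the $\nabla(X_d)$ respectively. So their cohomology lies in ghost number $0$.

For $i>0$, it follows that $H^i(X)$ is $H^{i+1}$ of the kernel of the surjection. For $i<0$, it is $H^{i-1}$ of the cokernel of the injection. Each step raises the lowest degree by at least $1/\ell$. Iterating proves vanishing in every degree.

(2) The claim holds for shifts of $\nabla(N)$, by Lemma 4.2. The coinduction functor $\tilde\nabla$ is exact, and $\Omega\tilde\nabla(Y)=Y$. Thus $Y\mapsto(\Omega\tilde\nabla Y)^{\mathfrak n}$ is exact, while $\Omega H\tilde\nabla$ is left exact. The five lemma, applied along the degree filtration of $Y$, proves the claim for every $\tilde\nabla(Y)$.

Every $X$ is the kernel of a map between two such modules. Both functors in (2) are left exact, so the claim follows.

(3) Let $M\subset HX$. Since $H$ is exact and commutes with unions, there is a largest $Y$ with $HY\subset M$. Passing to $X/Y$, we may assume $Y=0$.

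Suppose $M\ne0$, with lowest degree $d$. By (2) and Lemma 4.1, $M_d=N^{\mathfrak n}$ for a nonzero submodule $N\subset\Omega(X)_d$. Let $Y'$ be the subobject generated by $N$. It is a quotient of a shift of $\Delta(N)$, so $HY'$ is generated by $M_d$. Then $HY'\subset M$, a contradiction. ∎

## 5. The simple quotient

Let $\bar K\subset\mathcal W^k$ be the ideal of classes of cocycles lying in $K\otimes F$. From now on put
$$\mathcal W=\mathcal W^k/\bar K.$$
We show in §6 that this is the simple quotient.

**Lemma 5.1.** *For each $v\in K$, the vector $v\otimes1$ lies in a $\gamma$-stable, weight-graded $C^-$-submodule $\mathcal K\subset K\otimes F$ with two properties:*

1. *Its weights are bounded below.*
2. *It is spanned by cocycles of ghost number $0$ and by elements $u_{(-n)}w$, where $u$ is a generator of $C^-$, $n\ge1$ and $w\in\mathcal K$.*

*Proof.* Let $\Gamma\ni v$ be the sum of the first few Sugawara weight spaces of $K$. It is a finite-dimensional $\mathfrak g[t]$-module. Let $\operatorname{Ind}\Gamma$ be the induced untwisted $V^k(\mathfrak g)$-module, and put
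$$\tilde{\mathcal K}=C^-\cdot(\Gamma\otimes1)\subset\operatorname{Ind}\Gamma\otimes F.$$

The modes $u_{(n)}$, $n\geq 0$, of the generators of $C^-$ preserve $\Gamma\otimes1$. By PBW, $\tilde{\mathcal K}$ has a basis of ordered monomials in the $u_{(-n)}$, $n\ge1$, applied to a basis of $\Gamma$. So its weight spaces are finite-dimensional and its weights are bounded below.

It is a subcomplex, because for $y\in\Gamma$,
$$D(y\otimes1)=\sum_{\alpha,\ n\ge0}\pm\,\varphi^\alpha_{(-n-1)}(e_{\alpha(n)}y\otimes1).$$

Give $y$ the order $\operatorname{wt}y$. The right side then has lower order than $y$. So the associated graded complex is $S(R^-\otimes t^{-1}\mathbb C[t^{-1}])\otimes\Gamma$, with differential $D_1\otimes1$. Its cohomology lies in ghost number $0$.

Hence each homogeneous $y\in\Gamma$ extends to a cocycle $y+y'$, where $y'$ has the same weight and lower order. Such a $y'$ is a combination of nonempty monomials. Take $\mathcal K$ to be the image of $\tilde{\mathcal K}$ in $K\otimes F$. ∎

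**Lemma 5.2.** *Let $X\in\mathcal B$ be top-generated. If $\bar K$ kills $HX$, then $K$ kills $X$.*

*Proof.* Suppose that $Y=KX$ is nonzero, and let $d$ be its lowest degree. Fix $p\in X_0^{\mathfrak n}\otimes1$, and take $\mathcal K$ as in Lemma 5.1. For $w\in\mathcal K$ we have $w_mp\in C(Y)$, so $w_mp=0$ for $m>-d$. We prove $w_{-d}\,p=0$ by induction on the weight of $w$.

Suppose first that $w$ is a cocycle of ghost number $0$. Then $w_{-d}\,p$ lies in $Y_d^{\mathfrak n}=H(Y)_d$. This space embeds in $HX$, where the class of $w_{-d}\,p$ is zero by hypothesis.

Next consider an element $u_{(-n)}w$. Let $u_s$ be the mode of $u$ with $0<s\le1$. Since $p$ is singular, the Borcherds identity gives
$$\sum_{j\ge0}\binom{s+\operatorname{wt}u-1}{j}(u_{(j-n)}w)_{-d}\,p=\sum_{j\ge0}\binom{n+j-1}{j}u_{s-n-j}\,w_{-d+n+j-s}\,p .$$
The elements $w$ and $u_{(j-n)}w$, $j\ge1$, have smaller weight than $u_{(-n)}w$. Also $n+j-s\ge0$. So every term other than $(u_{(-n)}w)_{-d}\,p$ vanishes, which completes the induction.

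Thus the modes $v_{-d}$, $v\in K$, kill $X_0^{\mathfrak n}$. Their common kernel in $X_0$ is a $\mathcal U$-submodule, so it is all of $X_0$ by Lemma 4.1.

Since $X$ is top-generated and $K$ is an ideal, $Y$ is generated under $\hat{\mathfrak g}_-$ by the spaces $v_mX_0$. Hence $Y_d=0$, a contradiction. ∎

For Lie algebras the next result is due to Arakawa [A2].

**Proposition 5.3.** *The associated variety of $\mathcal W$ is $\overline{\mathbb O}_k\cap(f+\mathfrak g_{\bar0}^e)$. In particular $\mathcal W\ne0$.*

*Proof.* Let $\mathcal S=-f+\mathfrak g^e$, so that $\mathbb C[\mathcal S]=S(\mathfrak g^f)$ is positively graded. Define $\rho:C/C_2(C)\to\mathbb C[\mathcal S]$ by killing the generators of $F$ and restricting the currents, as linear functions, to $\mathcal S$.

We have $\rho(Du)=0$ for all generators $u$, so $\rho$ kills coboundaries. By (2), it induces an isomorphism $\mathcal W^k/C_2(\mathcal W^k)\cong\mathbb C[\mathcal S]$.

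Lemma 5.1 gives $\rho(K)\subset\rho(\bar K)+\mathbb C[\mathcal S]_+\,\rho(K)$. By the graded Nakayama lemma, $\rho(K)=\rho(\bar K)$. So the variety of $\mathcal W$ is $X_L\cap\mathcal S$, where $X_L$ is the variety of $L=L_k(\mathfrak g)$. Since $X_L$ is a cone, it remains to prove $X_L=\overline{\mathbb O}_k$ for $\mathfrak{osp}_{1|2n}$.

The inclusion $X_L\subset\overline{\mathbb O}_k$ follows from (Q3). For the converse, let $f\in\overline{\mathbb O}_k$ be arbitrary. Let $\mathfrak p=t^{-1}\mathfrak g[t^{-1}]$ act on $L$ by
$$at^{-m}\mapsto a_{(-m)}+\delta_{m,1}\chi(a).$$
Then $-f\in X_L$ if and only if $L$ has a nonzero $\mathfrak p$-invariant functional.

The subalgebra $L_k(\mathfrak{sp}_{2n})$ has a nonzero $\mathfrak p_{\bar0}$-invariant functional, supported in weight $0$. By (Q3) it extends to a functional $\omega$ on $L$ with the same properties.

The space $L$ is spanned by vectors $by$, where $b\in U(\mathfrak p_{\bar0})$ and $y$ is an ordered monomial in odd modes applied to the vacuum. The weights of these $y$ are bounded below, because odd modes are not repeated and only finitely many of them have non-positive weight.

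Let $\psi$ be an odd current. Commuting $b$ to the left expresses $\omega(\psi_{(-m)}by)$ through values $\omega(\psi'_{(-m')}y)$ with $m'\ge m$. For large $m$ these vanish for weight reasons, uniformly in $b$ and $y$.

So $\omega$ is invariant under $\mathfrak q=\mathfrak p_{\bar0}+t^{-m}\mathfrak g[t^{-1}]$ for some $m$. Hence $U(\mathfrak p)\omega$ is a quotient of $\operatorname{Ind}_{\mathfrak q}^{\mathfrak p}\mathbb C$. This induced module is finite-dimensional and graded by powers of $t$, so $\mathfrak p$ acts nilpotently on it. Therefore $U(\mathfrak p)\omega$ contains a nonzero $\mathfrak p$-invariant functional. ∎

## 6. Proof of (A), (B), (D) and the Corollary

### Part (A)

*Step 1: top-generated $\mathcal W$-modules are top-cogenerated.* Let $M$ be top-generated, and put $N=Q\otimes_{\mathsf W}M_0$. By Lemma 4.2 and Proposition 4.3, $M=HX$ for a quotient $X$ of $\Delta(N)$ with $X_0=N$.

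By Lemma 5.2, $X$ is an $L_k(\mathfrak g)$-module. By Proposition 3.4, $\Omega(X)=N$. By Proposition 4.3(2), $\Omega(M)=M_0$. We have also shown:
$$\text{if $E$ is a $\mathrm{Zhu}_\gamma(\mathcal W)$-module, then $Q\otimes_{\mathsf W}E$ is an $A\otimes\mathbb A$-module.}\tag{3}$$

Apply Step 1 with $\gamma=1$ to the vacuum module. Every nonzero ideal of $\mathcal W$ then contains the vacuum. Since $\mathcal W\neq0$, we conclude that $\mathcal W=\mathcal W_k(\mathfrak g,f)$.

*Step 2: top-cogenerated modules are top-generated.* Let $M$ be top-cogenerated. Its contragredient $M'=\bigoplus M_d^*$ is a graded $\gamma^{-1}$-twisted module.

For $d>0$, the finitely many modes $w^i_m$ with $0<m\le d$ embed $M_d$ in a finite sum of lower components. Dualizing shows that $M'$ is top-generated. By Step 1 it is top-cogenerated.

Now consider the annihilator in $M'$ of the submodule generated by $M_0$. It is a graded submodule with zero top, so it is zero. Hence $M_0$ generates $M$.

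*Step 3.* Let $M$ be any graded module. Let $M^1$ be the submodule generated by $M_0$, and let $M^2$ be the largest graded submodule with zero top. Step 1 gives $M^1\cap M^2=0$. Step 2, applied to $M/M^2$, gives $M=M^1\oplus M^2$.

Step 1 also gives $\Omega\mathbb V(E)=E$ for every $E$, and $M^1\cong\mathbb V(M_0)$. Repeating the argument for $M^2$, degree by degree, gives $M\cong\mathbb V(\Omega M)$. So the unit and counit of the adjunction are isomorphisms. ∎

### Part (B)

Let $\mathcal N$ be the category of Whittaker $A\otimes\mathbb A$-modules $N$ with $\dim N^{\mathfrak n}<\infty$. Define $\mathcal N^{ev}$, $\mathcal U^{ev}$ and $\mathbb A^{ev}$ in the same way for $\mathfrak g_{\bar0}$. Let $Z$ be the centralizer of the triple in the connected subgroup of $G$ with Lie algebra $\mathfrak r$.

**Lemma 6.1.** *The categories $\mathcal N^{ev}$ and $\mathcal N$ are semisimple, with finitely many simple objects. The simple objects of $\mathcal N^{ev}$ killed by a given $J_\lambda$ are all conjugate under $Z$.*

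*Proof.* For $\mathcal N^{ev}$, Lemma 3.2 lets us fix $J_\lambda$. The centre of $\mathfrak r$ then acts by scalars, so (Q5) applies.

Let $E$ be the space of invariants of a nonzero object killed by $J_\lambda$. Then $(\operatorname{Ann}E)^\dagger=J_\lambda$, because $J_\lambda$ is maximal. By (Q5), the ideal $\bigcap_{z\in Z}z\operatorname{Ann}E$ does not depend on $E$.

Taking $E$ simple shows that this ideal is the intersection of one finite $Z$-orbit of maximal ideals of finite codimension. This proves the claims about $\mathcal N^{ev}$.

Restriction sends $\mathcal N$ to $\mathcal N^{ev}$. Indeed, $N^{\mathfrak n_{\bar0}}=\operatorname{Hom}_{\mathfrak n}(\operatorname{Ind}_{\mathfrak n_{\bar0}}^{\mathfrak n}\mathbb C,N)$, and the induced module has a finite filtration by trivial modules.

So every exact sequence in $\mathcal N$ splits over $\mathcal U^{ev}$. Apply the projection of Lemma 3.3 to the space of $\mathbb A^{ev}$-linear maps. Then average over the remaining finite-dimensional Clifford factor of $\mathbb A$. This gives a splitting over $\mathcal U$.

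Finally, each simple object of $\mathcal N$ is a quotient of $\mathcal U\otimes_{\mathcal U^{ev}}N_0$ for one of the finitely many simple $N_0\in\mathcal N^{ev}$. This module has a finite $\mathcal U^{ev}$-filtration by modules $V\otimes N_0$, with $V$ a finite-dimensional $\mathfrak r$-module. These have finite-dimensional spaces of $\mathfrak n_{\bar0}$-invariants, and hence finite length by Lemma 4.1. So there are finitely many simple quotients. ∎

By (3) and Lemmas 4.1 and 6.1, the finite-dimensional $\mathrm{Zhu}_\gamma(\mathcal W)$-modules are semisimple, and there are finitely many simple ones.

An ordinary module is a direct sum of graded modules with finite-dimensional components. By (A), it is a direct sum of simple modules $\mathbb V(E)$ with $E$ finite-dimensional. Each occurs finitely often, because the weight spaces are finite-dimensional. This proves (B). ∎

### Part (D) and the Corollary

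The first claim of (D) is Proposition 5.3. If $f\in\mathbb O_k$, the variety is a point, so $\mathcal W$ is lisse. Its twisted Zhu algebra is then finite-dimensional, and it is semisimple by the proof of (B). By (A), every positive-energy $\gamma$-twisted module is semisimple.

For the Corollary, let $b$ be the denominator of $k$. By [A2], $\mathbb O_k$ is the principal orbit of $\mathfrak{sp}_{2n}$ if $b$ is odd and $b\ge2n$, or if $b$ is even and $b\ge 2(2n-1)$.

- If $p+q$ is even, then $b=q$ is odd, and (1) reads $p\ge2n+1$.
- If $p+q$ is odd, then $b=2q$, and (1) reads $p\ge2n-1$.

In both cases (D) applies with $f$ principal. ∎

## 7. Proof of (C)

Here $\gamma=1$, so $\mathfrak l=\bigoplus_{j\in\mathbb Z}\mathfrak g_j$ and $\mathbb A=\mathbb C$. The main point is that contragredients preserve $C_1$-cofiniteness.

**Lemma 7.1.** *Two simple objects $N,\tilde N\in\mathcal N$ on which $\mathcal Z$ acts by the same character are $Z$-conjugate, up to parity.*

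*Proof.* By Lemma 3.3, both are modules over the same simple factor $A'$ of $A$, and both are faithful over it. Choose a factor $U/J_\lambda$ of $A^{ev}$ whose identity element $\epsilon$ has nonzero image in $A'$.

Put $B=\epsilon A'_{\bar0}\epsilon$. Its adjoint weights lie in the root lattice of $\mathfrak r$, since a sum of two odd roots of $\mathfrak l$ does. By Lemma 3.1,
$$B=(U/J_\lambda)\otimes\Sigma,$$
where $\Sigma=B^{\mathfrak r}$ is a finite-dimensional algebra on which $Z$ acts trivially.

Each of $\epsilon N_{\bar0}$ and $\epsilon N_{\bar1}$ is zero or a simple $B$-module, and likewise for $\tilde N$. By faithfulness, every simple $\Sigma$-module occurs in $\epsilon N$ and in $\epsilon\tilde N$. After changing parities we may therefore write
$$\epsilon N_{\bar0}=N_0\otimes V,\qquad\epsilon\tilde N_{\bar0}=\tilde N_0\otimes V,$$
with $V$ a simple $\Sigma$-module and $N_0,\tilde N_0$ simple objects of $\mathcal N^{ev}$ killed by $J_\lambda$.

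By Lemma 6.1, these two $B$-modules become isomorphic after twisting by an element of $Z$. Finally, $N$ is the unique simple quotient of $A'\epsilon\otimes_B\epsilon N_{\bar0}$, and the same holds for $\tilde N$. ∎

**Lemma 7.2.** *If $M$ is a simple ordinary $\mathcal W$-module, then $M'$ is, up to parity, the twist of $M$ by a conformal automorphism of $\mathcal W$.*

*Proof.* We compare the characters of $\mathcal Z$ attached to $M$ and $M'$.

As in [DSK], the natural map $\mathrm{Zhu}(\mathcal W^k)\to H^0(\mathrm{Zhu}\,C)$ is an isomorphism. Indeed, by PBW, the complex $\mathrm{Zhu}\,C=U(\mathfrak a_0)$ is the tensor product of two subcomplexes. One is generated by the zero modes of $C^-$ and is isomorphic to $P(Q)$. The other is the enveloping algebra of the acyclic Lie superalgebra spanned by the $\varphi_{a,0}$ and $[D,\varphi_{a,0}]$, and has cohomology $\mathbb C$. Now apply Lemma 4.1.

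Each $z\in\mathcal Z$ is a cocycle in $\mathrm{Zhu}\,C$. Its class acts on $N^{\mathfrak n}$ as $z$ does.

The top of $M'$ is the dual of the top of $M$, through the anti-automorphism $\phi$ induced by $v\mapsto e^{L_1}e^{\pi iL_0}v$. The conformal vector of $C$ is a cocycle, so $\phi$ can be computed in $\mathrm{Zhu}\,C$.

On currents, $L_1a=-2k(x|a)$. It follows that $\phi$ multiplies the generator $a_0-k(x|a)$, $a\in\mathfrak l_j$, by $-(-1)^j$. So $\phi$ is the antipode of $U(\mathfrak l)$ composed with an inner automorphism. On $\mathcal Z$ it is the antipode.

We claim there is an automorphism $\sigma$ of $\mathfrak g$ that fixes the triple and induces the antipode on $\mathcal Z$.

- For $\mathfrak{osp}_{1|2n}$ we have $\mathfrak l=\mathfrak{osp}_{1|2r}\oplus\mathfrak{sp}_{2n-2r}$. Its finite-dimensional simple modules are self-dual and separate the elements of $\mathcal Z$. So we may take $\sigma=1$.
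- For a Lie algebra, take a Chevalley involution that is $-1$ on $\mathfrak h\ni x$. It preserves $\mathfrak l$ and induces the antipode on $\mathcal Z$. The elements $-x$ and $x$ are conjugate in $\mathfrak l$. By Malcev's theorem, composing with a suitable inner automorphism from $\mathfrak l$ gives an automorphism that fixes the triple.

The automorphism $\sigma$ and the elements of $Z$ act on $C$, commute with $D$, and preserve $K$ and the conformal vector. So they act on $\mathcal W$.

The Whittaker modules attached to $M'$ and to the twist $M^\sigma$ have the same central character. Lemma 7.1 and (A) finish the proof. ∎

Conformal automorphisms preserve $C_1$-cofiniteness. By (B) and Lemma 7.2, the $C_1$-cofinite ordinary modules are therefore closed under contragredients. By (Q6), they form a braided tensor category.

Lemma 7.2 also gives $\mathcal W'\cong\mathcal W$. The symmetries of intertwining operators then give
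$$\operatorname{Hom}(M\boxtimes N,\mathcal W)\cong\operatorname{Hom}(M\boxtimes N,\mathcal W')\cong\operatorname{Hom}(M,N').$$
So the category is an r-category. By (B), it is semisimple with finitely many simple objects. By (Q7), it is rigid. This completes the proof of the Theorem. ∎
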